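\documentclass[11pt,a4paper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cW}{\mathcal W}
\newcommand{\cS}{\mathcal S}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\avg}{\operatorname{avg}}

\title{On intervals in sums of analytic self-conformal sets on the real line}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Moreira and Yoccoz proved that the sum of two generic regular Cantor sets contains an interval when their dimensions add up to more than one. Their proof is by random perturbation and does not decide any prescribed pair. We give a separation condition on the dual IFSs of two analytic systems under which the conclusion holds for the pair itself, in the whole supercritical range, for every slope, and stably under $\mathcal C^2$ perturbations. Moreover, convolutions of the self-conformal measures have H\"older continuous densities. The condition holds on a dense set of pairs, and for every pair consisting of a real quadratic Cantor Julia set and a continued fraction Cantor set.
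\end{abstract}

\section{Introduction and main results}

A finite family of contractions of an interval, called an iterated function system (IFS), has a unique non-empty compact invariant set, its attractor. When the pieces of an attractor overlap, or when a product of two attractors is projected to the line, one expects the result to be as large as a count of dimensions allows.

For the dimension itself, much of this is now known. Hochman \cite{Ho} proved it for exponentially separated self-similar systems, and Rapaport \cite{Ra} did so for analytic systems. B\'ar\'any, Kolossv\'ary and Troscheit \cite{BKT} introduced the \emph{dual IFS}, whose separation gives a verifiable and generic criterion for Rapaport's hypothesis. The exact overlaps conjecture for self-similar measures on the line has since been proved \cite{OA,KK}.

When the count exceeds one, the prediction is topological: the set should contain an interval. The classical case is the sum $K+K'$ of two dynamically defined Cantor sets, which governs homoclinic tangencies of surface diffeomorphisms. Newhouse \cite{Ne} found intervals when the sets are thick enough. Palis \cite{Pa} conjectured that generically $K+K'$ either has measure zero or contains an interval, and Sannami \cite{Sa} showed that this can fail for individual $\mathcal C^\infty$ pairs. Moreira and Yoccoz \cite{MY} proved the conjecture: among pairs with $\dim_{\rm H}K+\dim_{\rm H}K'>1$, an open and dense set has stable intersections.

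Less is known about a prescribed pair. Under mild non-linearity or irrationality assumptions the sum has the expected dimension, by Moreira \cite{Mo} and by Hochman and Shmerkin \cite{HS}. Algom, Rodriguez Hertz and Wang \cite{ARW2} recently obtained absolute continuity for convolutions and projections of specific fractal measures. Dimension and absolute continuity describe almost every point of the sum, whereas an interval requires control of every point. We know of no earlier criterion that produces an interval for a prescribed non-linear pair throughout the range $\dim_{\rm H}K+\dim_{\rm H}K'>1$.

The purpose of this article is to show that separation of the dual systems is such a criterion.

\subsection{Notations and main results}

Let $I=[0,1]$. We call $\Phi=(f_i)_{i\in\mathcal I}$, with $2\le\#\mathcal I<\infty$, an \emph{analytic Cantor system} if the $f_i$ are real analytic on $I$, satisfy $0<|f_i'|<1$, and the intervals $f_i(I)$ are pairwise disjoint subsets of $(0,1)$. For a word $u=i_1\dots i_n$ write $f_u=f_{i_1}\circ\dots\circ f_{i_n}$.

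The dual IFS of \cite{BKT} consists of the operators $F_ih=f_i'\cdot h\circ f_i+f_i''/f_i'$. Its natural projection is
\[
H^\Phi_\theta=\lim_{n\to\infty}F_{\theta_1}\cdots F_{\theta_n}0
=\lim_{n\to\infty}\frac{f_{\theta_n\dots\theta_1}''}{f_{\theta_n\dots\theta_1}'},
\qquad\theta\in\mathcal I^{\mathbb N}.
\]
The limit is uniform on a complex neighbourhood of $I$. The dual IFS satisfies the strong separation condition (SSC) exactly when $\theta\mapsto H^\Phi_\theta$ is injective.

Let $\Psi=(g_j)_{j\in\mathcal J}$ be a second analytic Cantor system. Denote the attractors of $\Phi$ and $\Psi$ by $K$ and $K'$. To each $(\theta,\zeta)\in\mathcal I^{\mathbb N}\times\mathcal J^{\mathbb N}$ we attach the differential equation
\begin{equation}\label{eq:ode}
G''(x)=H^\Phi_\theta(x)\,G'(x)-H^\Psi_\zeta(G(x))\,G'(x)^2 .
\end{equation}
Its solutions are the curves that one sees in the limit when magnifying a straight line around $K\times K'$ along the addresses $\theta$ and $\zeta$.

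\begin{definition}
The duals of $\Phi$ and $\Psi$ are \emph{jointly separated} if no non-constant $G\colon I\to I$ solves \eqref{eq:ode} for two different pairs $(\theta,\zeta)$.
\end{definition}

Joint separation implies the SSC for each dual, because \eqref{eq:ode} always has non-constant solutions $I\to I$ of small slope. Our first main result is the following.

\begin{theorem}\label{thm:sets}
Suppose that the duals of $\Phi$ and $\Psi$ are jointly separated and that $\dim_{\rm H}K+\dim_{\rm H}K'>1$. Then $a(K)+b(K')$ is the closure of its interior for all real analytic $a,b\colon I\to\R$ with non-vanishing derivatives. In particular, $K+sK'$ contains an interval for every $s\neq0$.
\end{theorem}

The threshold is sharp, since the sum has measure zero when the dimensions add up to less than one. We deduce the theorem from a statement about the self-conformal measures $\mu=\sum p_i\,f_i\mu$ and $\nu=\sum q_j\,g_j\nu$, where $(p_i)$ and $(q_j)$ are positive probability vectors.

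\begin{theorem}\label{thm:meas}
Suppose that the duals are jointly separated, and that $\mu(B(x,r))\le Cr^{d_1}$ and $\nu(B(x,r))\le Cr^{d_2}$ for all $x$ and $r$, where $d_1+d_2>1$. Then for all $a,b$ as above, the convolution $a\mu*b\nu$ has a H\"older continuous density.
\end{theorem}

The intervals survive perturbations, which need not be analytic.

\begin{theorem}\label{thm:stable}
Under the assumptions of Theorem~\ref{thm:sets}, let $s\neq0$. There is an open set $U$, dense in $K+sK'$, with the following property. If $t\in U$, then $\hat t\in\hat K+s\hat K'$ whenever $\hat t$ is close to $t$ and $\hat K,\hat K'$ are the attractors of $\mathcal C^2$ systems sufficiently $\mathcal C^2$-close to $\Phi,\Psi$.
\end{theorem}

Finally, joint separation is a typical property.

\begin{theorem}\label{thm:dense}
Let $\Psi$ be an analytic Cantor system whose dual satisfies the SSC. The analytic Cantor systems $\Phi$ for which the two duals are jointly separated contain a set that is $\mathcal C^2$-dense and $\mathcal C^3$-open.
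\end{theorem}

The hypothesis on $\Psi$ holds on a $\mathcal C^2$-open and dense set by the proof of \cite[Theorem~1.4]{BKT}. Theorems~\ref{thm:sets} and~\ref{thm:meas} are proved in Section~\ref{sec:holder}, and Theorems~\ref{thm:stable} and~\ref{thm:dense} in Section~\ref{sec:stable}.

\subsection{Discussion}

\subsubsection{Concrete examples}

Let $\cS f=f'''/f'-\frac32(f''/f')^2$ be the Schwarzian derivative. The Schwarzian version of the dual projection, see \cite{BKT,Ka}, is $\cS_\theta=\lim_n\cS f_{\theta_n\dots\theta_1}$. It satisfies
\begin{equation}\label{eq:schw}
\cS_{i\theta}=(f_i')^2\cdot\cS_\theta\circ f_i+\cS f_i .
\end{equation}

\begin{proposition}\label{prop:ex}
Suppose that $\cS_\theta\not\equiv\cS_{\tilde\theta}$ whenever $\theta_1\neq\tilde\theta_1$. Suppose also that $\Psi$ consists of M\"obius maps and that its dual satisfies the SSC. Then the duals are jointly separated.
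\end{proposition}

\begin{proof}
By \eqref{eq:schw} and analyticity, $\theta\mapsto\cS_\theta$ is injective. Choose $\psi_\theta$ and $\psi_\zeta$ with $\psi_\theta''/\psi_\theta'=H^\Phi_\theta$ and $\psi_\zeta''/\psi_\zeta'=H^\Psi_\zeta$. Equation \eqref{eq:ode} says that $\psi_\zeta\circ G$ is an affine function of $\psi_\theta$. As $\psi_\zeta$ is M\"obius, $\cS G=\cS_\theta$. So $G$ determines $\theta$, and then \eqref{eq:ode} determines $H_\zeta^\Psi$, and hence $\zeta$.
\end{proof}

Put $\beta=\max_i\sup_I|\cS f_i|$ and $c=\max_i\sup_I|f_i'|$. By \eqref{eq:schw}, the first hypothesis holds if $\sup_I|\cS f_i-\cS f_j|>2\beta c^2/(1-c^2)$ for all $i\neq j$. This is a finite check, analogous to \cite[Proposition~1.8]{BKT}. The next example needs no numerical condition.

For $c<-2$, let $J_c\subset\R$ be the Julia set of $x^2+c$. For a finite set $B\subset\mathbb N$ with $\#B\ge2$, let $C(B)$ be the set of numbers in $(0,1)$ whose continued fraction digits all lie in $B$.

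\begin{corollary}
If $\dim_{\rm H}J_c+\dim_{\rm H}C(B)>1$, then $J_c+sC(B)$ contains an interval for every $s\neq0$.
\end{corollary}

\begin{proof}
The two sets are generated by $f_\pm(x)=\pm\sqrt{x-c}$ and by $g_j(y)=1/(j+y)$, $j\in B$. These become analytic Cantor systems after passing to an iterate, enlarging the convex hulls slightly and rescaling. None of these operations affects the conditions of Proposition~\ref{prop:ex}. One computes $H^\Psi_\zeta(y)=-2/(y+[\zeta_1;\zeta_2,\dots])$, so the dual of $\Psi$ satisfies the SSC.

The maps $f_\pm$ send $(c,c^2+c)$ into $(c,|c|)$, and $|c|<c^2+c$. So every $\cS_\theta$ continues analytically to $(c,c^2+c)$, where \eqref{eq:schw} remains valid. Since $\cS f_\pm=\frac38(x-c)^{-2}$, it follows from \eqref{eq:schw} that $\cS_\theta(x)\to\infty$ as $x\downarrow c$, for every $\theta$. As $x\uparrow c^2+c$ we have $f_-(x)\to c$ and $f_+(x)\to|c|$. Hence $\cS_\theta$ is unbounded near $c^2+c$ if $\theta_1=-$, and bounded there if $\theta_1=+$.
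\end{proof}

\subsubsection{The method}

An $L^1$ estimate shows that the density can oscillate at small scales only on a small set. We must show that, for \emph{every} $t$, the magnified copies of the line $x+y=t$ do not concentrate on this set.

The line meets exponentially many small rectangles of $K\times K'$. By joint separation, different rectangles give different magnified curves. Consequently, at every prescribed scale one finds pairs of curves that differ by more than a translation. Magnifying such a pair at two different places shows that the distribution of positions is almost invariant under a small translation. This rules out concentration.

Several ingredients have precedents. Renormalisation of configurations and the recurrence argument for Theorem~\ref{thm:stable} come from \cite{MY}. The reduction to finitely many derivatives follows \cite{Ra,BKT}. Growth of entropy across scales is the theme of \cite{Ho}, and working at an extremal exponent is as in Shmerkin \cite{Sh}. Entropy with Gaussian smoothing has been used for self-similar measures by Kittle and Kogler. The comparison of two continuations is in the spirit of the drift arguments of Benoist and Quint \cite{BQ} and of Brown and Rodriguez Hertz \cite{BRH}. The $L^1$ estimate, Lemma~\ref{lem:L1}, is an absolute continuity statement of the kind studied in \cite{ARW2}, and we claim no novelty for it.

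\subsubsection{What is not covered}

Theorem~\ref{thm:meas} needs some hypothesis on the \emph{pair}. If $\Phi=\Psi$ and $\mu=\nu$, then the law of $x-y$ under $\mu\times\mu$ has no bounded density, because $K$ has dimension less than one.

Our method does not apply to that case, to a pair in which one system is conjugate to a self-similar one, or to two M\"obius systems. In particular, it does not settle whether $C(\{1,2\})+C(\{1,2\})$ contains an interval. It also does not treat the attractor of a single IFS with overlaps.

\section{The key idea: configurations remember their past}\label{sec:conf}

Until the end of Section~\ref{sec:holder} we work under the hypotheses of Theorem~\ref{thm:meas}, and put $\sigma=d_1+d_2-1>0$. Logarithms are to base $2$. The constants in $\lesssim$, $\asymp$ and $O(\cdot)$ depend only on the two systems and the two measures, unless stated otherwise. Writing $p_u$ and $q_v$ for the products of the weights, we have $p_u\lesssim|f_u(I)|^{d_1}$ and $q_v\lesssim|g_v(I)|^{d_2}$.

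\subsection{Basic definitions and properties}

Let $\Omega$ be the complex $\eps_0$-neighbourhood of $I$. For small $\eps_0$, all $f_i$ and $g_j$ are contractions of $\Omega$ with non-vanishing derivatives. There is then a constant $\kappa$ such that all their compositions satisfy $|h''/h'|\le\kappa-1$ on $\Omega$, and such that the bound $|a''/a'|\le\kappa$ is preserved by precomposition with $f_i$ or $g_j$. Shrinking $\eps_0$, we assume $\kappa\eps_0\le1$.

A \emph{chart} is a holomorphic map $a$ on $\Omega$, real on $I$, with $a'\neq0$ and $|a''/a'|\le\kappa$. Since $\Omega$ is convex, a chart satisfies $|a(z)-a(z')|\asymp|a(I)||z-z'|$ on $\Omega$. We write $a_u=a\circ f_u$ and $b_v=b\circ g_v$. There is $c_0>0$ such that adding a letter multiplies $|a_u(I)|$ or $|b_v(I)|$ by at least $c_0$.

Fix a small $\eta>0$. A pair of charts $(a,b)$ is \emph{normalised} if
\[
c_0\eta<|a(I)|\le\eta\quad\text{and}\quad c_0<|b(I)|\le1 .
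\]
A pair of words $\omega=(u,v)$ has \emph{level} $T\in\mathbb N$ if $|a_u(I)|\le\eta2^{-T}$ and $|b_v(I)|\le2^{-T}$, and no proper prefix of $u$ or $v$ satisfies the corresponding inequality. Then $(2^Ta_u,2^Tb_v)$ is again normalised. The \emph{weight} of $\omega$ is
\[
w(\omega)=2^Tp_uq_v\lesssim2^{-\sigma T}.
\]

Given $t\in\R$, we call $\omega$ \emph{linked} if $\dist(t,a_u(K)+b_v(K'))\le\eta2^{-T}$. Prefixes of lower level of a linked pair are linked. The \emph{configuration} of a linked pair is
\[
G=b_v^{-1}\circ(t-a_u).
\]
The set $t-a_u(\Omega)$ lies within $O(\eta|b_v(I)|)$ of a point of $b_v(K')$, and $K'\subset(0,1)$. So for small $\eta$,
\begin{equation}\label{eq:G}
G\colon\Omega\to\Omega\text{ is holomorphic},\qquad G(I)\subset I,\qquad|G'|\asymp\eta .
\end{equation}
The same holds whenever $|a_u(I)|\asymp\eta|b_v(I)|$ and $\dist(t,a_u(K)+b_v(K'))\lesssim\eta|b_v(I)|$, with constants independent of $\eta$. We use this once, in Lemma~\ref{lem:geom}, and fix $\eta$ accordingly. From now on constants may depend on $\eta$.

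Differentiating $a_u+b_v\circ G=t$ twice gives
\begin{equation}\label{eq:odefin}
G''=\frac{a_u''}{a_u'}\,G'-\frac{b_v''}{b_v'}(G)\,(G')^2 .
\end{equation}

Let $\lambda_{a,b}=a\mu*b\nu$, and define
\[
M_T=\sup 2^T\lambda_{a,b}\big([t-2^{-T},t+2^{-T}]\big),
\]
where the supremum is over normalised pairs and $t\in\R$. Consider any family of pairs $(u,v)$ with $|a_u(I)|\asymp|b_v(I)|\asymp2^{-T}$ and $\dist(t,a_u(K)+b_v(K'))\lesssim2^{-T}$. The rectangles $f_u(K)\times g_v(K')$ have bounded overlap, so
\begin{equation}\label{eq:mass}
\sum2^Tp_uq_v\lesssim M_T .
\end{equation}
Decomposing $\lambda_{a,b}$ at level $T$ now gives $M_{T+T'}\lesssim M_TM_{T'}$. Also $M_T\gtrsim1$. Therefore
\begin{equation}\label{eq:Lambda}
\log M_T=\Lambda T+o(T)\quad\text{for some }\Lambda\ge0 .
\end{equation}

\subsection{Further analysis of configurations}

The \emph{$\ell$-suffix} of $u$ is its shortest suffix $u^1$ with $|f_{u^1}(I)|\le2^{-\ell}$, and similarly for $v$. Two pairs \emph{agree to depth $\ell$} if they have the same $\ell$-suffixes. Let $\|\cdot\|$ be the supremum norm on $\Omega$.

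The next lemma shows that a configuration remembers the last letters of its words, and that configurations behave like a finite-dimensional family.

\begin{lemma}\label{lem:geom}
There are integers $k,k_1\ge1$ and $C>0$ with the following properties. Put $V(G)=(G(i/k_1))_{i=0}^{k_1}$. Let $T$ be large, let $G,\tilde G$ be the configurations of two linked pairs of level $T$ for the same $(a,b,t)$, and let $\Delta=G-\tilde G$.
\begin{enumerate}
\item[(a)] $\|\Delta\|\lesssim|V(G)-V(\tilde G)|+2^{-T/2}$.
\item[(b)] If $\|\Delta\|\le2^{-d}$, where $C\le d\le T/2$, then the pairs agree to depth $\lfloor d/2k\rfloor$.
\item[(c)] For each $\rho>0$ there is $\ell_\rho$ such that, if the pairs agree to depth $\ell_\rho\le T/2$ and $x^0,\dots,x^k\in I$ are $\rho$-separated, then
\[
\|\Delta\|\lesssim\rho^{-k}\big(\max_i|\Delta(x^i)|+2^{-T/2}\big),
\]
with a constant independent of $\rho$.
\end{enumerate}
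\end{lemma}

\begin{proof}
Let $\ell\le T/2$ be the largest integer depth to which the pairs agree. Write them as $(u^0u^1,v^0v^1)$ and $(\tilde u^0u^1,\tilde v^0v^1)$, where $u^1,v^1$ are the $\ell$-suffixes. The map $G^0=b_{v^0}^{-1}\circ(t-a_{u^0})$ and its analogue $\tilde G^0$ satisfy \eqref{eq:G}. Put $\Delta^0=G^0-\tilde G^0$. Since $g_{v^1}\circ G=G^0\circ f_{u^1}$,
\begin{equation}\label{eq:transport}
|\Delta(x)|\asymp2^\ell|\Delta^0(f_{u^1}(x))|,\qquad x\in\Omega .
\end{equation}

We claim that there are $k\ge1$ and $\delta>0$ such that, for large $T$ and $\ell<\lfloor T/2\rfloor$,
\begin{equation}\label{eq:jet}
\max_{0\le i\le k}|(\Delta^0)^{(i)}(x)|\ge\delta\qquad\text{for all }x\in I .
\end{equation}
Otherwise take a sequence of counterexamples with $T,k\to\infty$ and $\delta\to0$. The lengths of $u^0,v^0,\tilde u^0,\tilde v^0$ tend to infinity. Along a subsequence, the reversed words converge to $\theta,\zeta,\tilde\theta,\tilde\zeta$. By maximality of $\ell$, the pairs $(u^0,v^0)$ and $(\tilde u^0,\tilde v^0)$ differ within their last $O(1)$ letters. So $(\theta,\zeta)\neq(\tilde\theta,\tilde\zeta)$.

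By Montel's theorem we may assume that $G^0$ and $\tilde G^0$ converge. The limits agree to infinite order at a point of $I$, so they are the same map $I\to I$. This map is non-constant by \eqref{eq:G}. By \eqref{eq:odefin}, it solves \eqref{eq:ode} for both pairs of indices. This contradicts joint separation and proves the claim.

Let $P$ be the Taylor polynomial of degree $k$ of $\Delta^0$ at $f_{u^1}(0)$, and let $\|P\|_*$ be its supremum on $f_{u^1}(\Omega)$. For large $\ell$ we have $|\Delta^0-P|\lesssim2^{-(k+1)\ell}$ on this set. Lagrange interpolation gives
\[
\|P\|_*\lesssim\rho^{-k}\Big(\max_i|\Delta^0(f_{u^1}(x^i))|+2^{-(k+1)\ell}\Big).
\]
If $\ell=\lfloor T/2\rfloor$, this and \eqref{eq:transport} give (c). If $\ell<\lfloor T/2\rfloor$, then $\|P\|_*\gtrsim2^{-k\ell}$ by \eqref{eq:jet}. For $\ell\ge\ell_\rho$ the remainder can then be absorbed. This gives (c), and also $\|\Delta\|\gtrsim2^{-k\ell}$.

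Take $\rho=1/k$, and let $k_1$ be a multiple of $k$. We obtain (a) and (b) when $\ell\ge\ell_{1/k}$. When $\ell<\ell_{1/k}$, Montel's theorem and \eqref{eq:jet} give $\sup_I|\Delta|\gtrsim1$. This is excluded in (b) if $C$ is large. Since $\Delta'$ is bounded on $I$, it also gives $|V(G)-V(\tilde G)|\gtrsim1$ once $k_1$ is large, which proves (a).
\end{proof}

\section{Proof of equidistribution along every line}\label{sec:flat}

For a linked pair $\omega=(u,v)$ of level $n$, put
\[
\hat a=2^n(a_u-a_u(0)),\qquad\hat b=2^n(b_v-b_v(0)),\qquad X=2^n(t-a_u(0)-b_v(0)).
\]
Thus $(\hat a,\hat b)$ is the shape of the magnified rectangle, and $X=O(1)$ is the position of the line in it. For a real random variable $X$ we write $X_z=\lfloor2^zX\rfloor$. The symbols $H(\cdot\mid\cdot)$ and $I(\cdot\,;\cdot\mid\cdot)$ denote entropy and mutual information.

\begin{proposition}\label{prop:flat}
For every $\eps\in(0,1)$ there is $c>0$ with the following property. Let $n\to\infty$ along a sequence, and let $N=N(n)$ be integers with $N/n\to c$. For each $n$, let $(a,b)$ be normalised, let $t\in\R$, and let $\omega$ be a random linked pair of level $n$ with
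\begin{equation}\label{eq:extremal}
\PP(\omega)\le2^{-\Lambda n+o(n)}w(\omega).
\end{equation}
Then for all large $n$ there is a discrete random variable $\cF$, each value of which determines $(\hat a,\hat b)$ on $I$ up to an error $O(2^{-N})$, such that
\[
H(X_N\mid\cF)>(1-\eps)N .
\]
\end{proposition}

\subsection{Preliminaries}

Let $\omega_T=(u_T,v_T)$ be the prefix of $\omega$ of level $T$, and let $G_T$ be its configuration. For $T\le T'$, let $Q_{T,T'}$ be the pair of words with $\omega_{T'}=\omega_TQ_{T,T'}$, and put
\[
Q_T=Q_{T,n},\qquad w(Q_{T,T'})=w(\omega_{T'})/w(\omega_T)\lesssim2^{-\sigma(T'-T)}.
\]
For a pair of words $Q$, let $f_Q$ and $g_Q$ be the two corresponding compositions. Set
\[
\beta_T=2^Tb_{v_T}',\qquad x_T=f_{Q_T}(0),\qquad y_T=g_{Q_T}(0).
\]
Since $X=2^n\big(b_{v_T}(G_T(x_T))-b_{v_T}(y_T)\big)=O(1)$, we have
\begin{equation}\label{eq:X}
G_T(x_T)-y_T=O(2^{T-n}),\qquad X=2^{n-T}\beta_T(y_T)\big(G_T(x_T)-y_T\big)+O(2^{T-n}).
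\end{equation}

We call $T$ \emph{admissible} if $4n/5\le T\le n-3kN$. For such $T$ define, taking integer parts coordinatewise,
\[
V_T(d)=\lfloor2^dV(G_T)\rfloor,\qquad C_T=\big(V_T(n-T),\lfloor2^N\beta_T(0)\rfloor\big),\qquad\cF_T=(C_T,Q_T).
\]
We only use depths $d\le n-T+N\le T/2$, so the error $2^{-T/2}$ in Lemma~\ref{lem:geom} is harmless.

One random variable \emph{nearly determines} another if each value of the first is compatible with $O(1)$ values of the second. The conditional entropy is then $O(1)$ under any law. Tildes refer to a second outcome.

\begin{lemma}\label{lem:cells}
Let $T\le T'$ be admissible.
\begin{enumerate}
\item[(a)] If $C_T=\tilde C_T$, then $\|G_T-\tilde G_T\|\lesssim2^{T-n}$, the pairs $\omega_T$ and $\tilde\omega_T$ agree to depth $N$, and $\sup_I|\beta_T-\tilde\beta_T|\lesssim2^{-N}$. If also $Q_T=\tilde Q_T$, then the two values of $(\hat a,\hat b)$ differ by $O(2^{-N})$, and
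\begin{equation}\label{eq:dX}
X-\tilde X=2^{n-T}\beta_T(y_T)\,(G_T-\tilde G_T)(x_T)+O(2^{-N}).
\end{equation}
\item[(b)] $\cF_T$ nearly determines $Q_{T,T'}$ and $\cF_{T'}$. Conversely, $(V_T(n-T),Q_{T,T'},C_{T'})$ nearly determines $C_T$.
\item[(c)] Let $L$ be fixed, let $n$ be large, and let $n-T\le d\le n-T+N$. Then $V_{T+L}(d-L)$ nearly determines $Q_{T,T+L}$ and $V_T(d-kL)$, with constants independent of $L$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The first two claims follow from Lemma~\ref{lem:geom}(a) and (b). By bounded distortion, the $N$-suffix of $v_T$ determines the function $\beta_T/\beta_T(0)$ up to $O(2^{-N})$. This gives the third claim. The identity $2^Ta_{u_T}'=-\beta_T(G_T)G_T'$ gives the same bound for $2^Ta_{u_T}'$. The claim about $(\hat a,\hat b)$ follows by the chain rule, and \eqref{eq:dX} follows from \eqref{eq:X}.

(b) The words of $Q=Q_{T,T'}$ are prefixes of those of $Q_T$, with $|f_Q(I)|\asymp|g_Q(I)|\asymp2^{T-T'}$. This leaves $O(1)$ choices. For two outcomes with the same $Q$,
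\begin{equation}\label{eq:fwd}
|(G_{T'}-\tilde G_{T'})(x)|\asymp2^{T'-T}|(G_T-\tilde G_T)(f_Q(x))| .
\end{equation}
Moreover $\beta_{T'}(0)=2^{T'-T}\beta_T(g_Q(0))\,g_Q'(0)$. Together with (a), these relations give the first statement. The second follows from the last identity, since $V_T(n-T)$ determines $\beta_T/\beta_T(0)$ up to $O(2^{-N})$.

(c) Two outcomes with the same $V_{T+L}(d-L)$ agree at level $T+L$ to a depth that tends to infinity with $n$. This leaves $O(1)$ choices for $Q=Q_{T,T+L}$. If $Q$ is also the same, then they agree at level $T$ to a depth that tends to infinity. By \eqref{eq:fwd}, $|G_T-\tilde G_T|\lesssim2^{-d}$ on $f_Q(I)$. Lemma~\ref{lem:geom}(c) with $\rho\asymp2^{-L}$ now gives $\|G_T-\tilde G_T\|\lesssim2^{kL-d}$.
\end{proof}

A \emph{second continuation at time $T$} is a copy $Q_T'$ of $Q_T$ that is conditionally independent of $\omega$ given $\omega_T$. Then $\omega'=\omega_TQ_T'$ has the same law as $\omega$. Primes on $X$, $x_T$, $y_T$ and $\cF_T$ refer to $\omega'$.

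\begin{lemma}\label{lem:ent}
Assume \eqref{eq:extremal}. Uniformly over admissible $T$:
\begin{enumerate}
\item[(a)] $I(\omega;Q_T'\mid C_T)=o(n)$;
\item[(b)] $\max_Q\PP(Q_T=Q)\le2^{-\sigma(n-T)+o(n)}$.
\end{enumerate}
Moreover:
\begin{enumerate}
\item[(c)] for each $\eta_1>0$ there is $\ell$, independent of $c$, such that the following holds for large $n$. On every interval of at least $N$ admissible times, the average of $\PP(|x_T-x_T'|<2^{-\ell})$ is at most $\eta_1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\Gamma(T)=H(\omega_T)+\E\log w(\omega_T)$. By Jensen's inequality and \eqref{eq:mass},
\[
\Gamma(T)\le\log M_T+O(1),\qquad\Gamma(n)-\Gamma(T)\le\log M_{n-T}+O(1).
\]
By \eqref{eq:extremal}, $\Gamma(n)\ge\Lambda n-o(n)$. Hence $\Gamma(T)=\Lambda T+o(n)$ for all $T\le n$. In particular,
\[
H(Q_T\mid\omega_T)+\E\log w(Q_T)=\Lambda(n-T)+o(n).
\]

Fix a value of $C_T$ and one outcome having it. By \eqref{eq:X} and Lemma~\ref{lem:cells}(a), every compatible value of $Q_T$ gives a rectangle within $O(2^{T-n})$ of the graph of that outcome's $G_T$. So by \eqref{eq:mass} these values have total weight $O(M_{n-T})$. Therefore
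\[
H(Q_T\mid C_T)+\E\log w(Q_T)\le\Lambda(n-T)+o(n).
\]
The information in (a) equals $H(Q_T\mid C_T)-H(Q_T\mid\omega_T)$, which proves (a).

For (b), sum \eqref{eq:extremal} over $\omega_T$, and use \eqref{eq:mass} and $\Lambda\ge0$.

For (c), fix $\ell$, write $Q=Q_{T,T+\ell}$, and set
\[
\xi_T=\log(CM_\ell)-\log\frac{w(Q)}{\PP(Q\mid\omega_T)} .
\]
Here $C$ is chosen by \eqref{eq:mass} so that $\E2^{-\xi_T}\le1$. The negative part of $\xi_T$ then has mean at most $1$. Also,
\[
\E\xi_T=\log(CM_\ell)-\big(\Gamma(T+\ell)-\Gamma(T)\big),
\]
and the average of this over the interval is $\log(CM_\ell)-\Lambda\ell+o(1)$. By \eqref{eq:Lambda} and Markov's inequality, the average of $\PP(\xi_T>\sigma\ell/2)$ is as small as we wish when $\ell$ is large.

If $\xi_T\le\sigma\ell/2$, then $\PP(Q\mid\omega_T)\lesssim2^{-\sigma\ell/2}$. So on average the two continuations coincide up to level $T+\ell$ with small probability. If they do not coincide, then $|x_T-x_T'|+|y_T-y_T'|\gtrsim2^{-\ell}$, because distinct cylinders are separated by gaps. By \eqref{eq:X}, this forces $|x_T-x_T'|\gtrsim2^{-\ell}$. Enlarging $\ell$ by a constant proves (c).
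\end{proof}

We measure the failure of equidistribution at a given scale with Gaussian noise. Let $X=O(1)$ be a real random variable, let $\mathcal A$ be a discrete one, and let $Z$ be an independent standard Gaussian. For real $j\ge0$ and $r=2^{-j}$, define
\[
e(y)=-\E[Z\mid X+rZ=y,\mathcal A],\qquad S_j^{X,\mathcal A}(x)=e(X+rx).
\]
The function $e$ depends only on $j$ and on the value of $\mathcal A$.

\begin{lemma}\label{lem:gauss}
Write $S_j=S_j^{X,\mathcal A}$. The function $x\mapsto S_j(x)+x$ is non-decreasing, and $\E S_j(Z)^2=-\E[S_j(Z)Z]\le1$. Moreover,
\[
\int_0^N\E S_j(Z)^2\,dj=N-H(X_N\mid\mathcal A)+O(1).
\]
\end{lemma}

\begin{proof}
We have $y+re(y)=\E[X\mid X+rZ=y,\mathcal A]$. The derivative of this function is a conditional variance divided by $r^2$, so it is non-negative. The second claim holds because $-S_j(Z)$ is a conditional expectation of $Z$.

By de Bruijn's identity \cite[Theorem~17.7.2]{CT}, the differential entropy $h(X+2^{-j}Z\mid\mathcal A)$ has derivative $-\E S_j(Z)^2$ in $j$. It equals $O(1)$ at $j=0$, and $H(X_N\mid\mathcal A)-N+O(1)$ at $j=N$.
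\end{proof}

\subsection{Proof of Proposition~\ref{prop:flat}}

We will choose constants $R,A,\eta_1,\ell,L,m,\delta',i_0,c$ in this order. In this proof, implied constants may also depend on $\eps$, but not on $\eta_1$ or any later constant. By Lemma~\ref{lem:cells}(a), it is enough to reach a contradiction from the assumption that, along a subsequence,
\[
H(X_N\mid\cF_T)\le(1-\eps)N\quad\text{for all admissible }T .
\]

\paragraph{Step 1: times without entropy gain, and rough scales.}
Let $T_i=n-3kNR^i$ for $0\le i\le i_0$, where $R\geq 3$ is an integer. These times are admissible if $c$ is small. Since $0\le H(X_N\mid\cF_T)\le N+O(1)$, there are consecutive ones, $T_+=T_i$ and $T_-=T_{i+1}$, with
\begin{equation}\label{eq:nogain}
H(X_N\mid\cF_{T_+})-H(X_N\mid\cF_{T_-})\le N/i_0+o(n).
\end{equation}
Put $\cF=\cF_{T_+}$ and $S_j=S_j^{X,\cF}$. By Lemma~\ref{lem:gauss}, the set
\[
\mathcal J_*=\{j\in[0,N-m]:\E S_j(Z)^2\ge\eps/2\}
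\]
has length at least $\eps N/3$ for large $n$.

Let $E_j$ be the event that the oscillation of $S_j$ on $[-A,A]$ is at least $\eps/4$. If $Z^*$ is another independent Gaussian, then by Cauchy--Schwarz
\[
\E S_j(Z)^2=\E\big[(S_j(Z^*)-S_j(Z))Z\big]\le\frac\eps4+2\Big(\PP(E_j)+\E\big[Z^2;\max(|Z|,|Z^*|)>A\big]\Big)^{1/2}.
\]
So we can fix $A$ such that $\PP(E_j)\ge\eps^2/100$ for all $j\in\mathcal J_*$. Let $\PP_j=\PP(\,\cdot\mid E_j)$, and write $H_j$ and $I_j$ for entropy and information under $\PP_j$.

From now on $T$ ranges over the integers in $[T_-+N,T_+-L]$. The symbol $\avg$ denotes the average over these $T$ and over $j\in\mathcal J_*$.

\paragraph{Step 2: two continuations see the same local picture.}
Take a second continuation at time $T$. Put $\cF'=\cF'_{T_+}$ and
\[
\cH=(C_{T_-},Q_{T_-,T},C_T,Q_T,Q_T',\cF,\cF').
\]
By Lemma~\ref{lem:cells}(b), the pair $(\cF_{T_-},Q_T')$ nearly determines $\cH$. By Lemma~\ref{lem:ent}(a), once $C_T$ is known, conditioning on $Q_T'$ lowers the entropy of any function of $\omega$ by $o(n)$. Hence \eqref{eq:nogain} gives
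\begin{equation}\label{eq:H}
H(X_N\mid\cF)-H(X_N\mid\cH)\le N/i_0+o(n).
\end{equation}
By symmetry, the same holds for $X'$ and $\cF'$.

Next, $\cH$ determines $X'-X$ up to $O(2^{-N})$. To see this, take two outcomes with the same $\cH$, and apply \eqref{eq:dX} at time $T_-$ to each continuation. The points $(x_{T_-},y_{T_-})$ and $(x'_{T_-},y'_{T_-})$ are within $O(2^{T_--T})=O(2^{-N})$ of each other. The functions $\beta_{T_-}$ and $2^{n-T_-}(G_{T_-}-\tilde G_{T_-})$ are bounded in $\mathcal C^1(I)$. So $X-\tilde X$ and $X'-\tilde X'$ differ by $O(2^{-N})$, as claimed.

Choose a function $D$ of $\cH$ such that $Y:=X+D$ satisfies $Y-X'=O(2^{-N})$. Then \eqref{eq:H} also holds for $Y$ and $\cF'$. Since $D$ is known given $\cH$, we have $S_j^{X,\cH}=S_j^{Y,\cH}$. Put $S_j'=S_j^{Y,\cF'}$.

By orthogonality of conditional expectations,
\[
\E\big(S_j^{X,\cH}(Z)-S_j(Z)\big)^2=\E S_j^{X,\cH}(Z)^2-\E S_j(Z)^2,
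\]
and likewise for $Y$. Lemma~\ref{lem:gauss} and \eqref{eq:H} therefore give
\[
\int_0^N\E\big(S_j(Z)-S_j'(Z)\big)^2\,dj\le4N/i_0+o(n).
\]
Call an outcome \emph{typical} if $\int_{-A-3}^{A+3}|S_j-S_j'|\,dx\le\delta'$. By Cauchy--Schwarz and Markov's inequality,
\begin{equation}\label{eq:typ}
\avg\PP_j(\text{not typical})\lesssim\frac1{i_0\delta'^2}+o(1).
\end{equation}

\paragraph{Step 3: the second position is not determined by the first.}
Let $z=\lfloor j\rfloor+m$ and $d=n-T+z$, where $m\ge kL$. Define
\[
h(T)=H_j\big(Q_T,V_T(n-T+z)\mid\cF,X_z\big).
\]
The variable $(\cF,X_z)$ takes $2^{O(n-T_+)}$ values. So by Lemma~\ref{lem:ent}(b),
\[
h(T)\ge\sigma(n-T)-O(n-T_+)-o(n).
\]
For $T$ within $L$ of $T_+$, counting values gives $h(T)=O(n-T_+)$. Recall that $n-T_-=R(n-T_+)$ and $N\le n-T_+$. We can therefore fix $R$, depending only on the systems and the measures, such that telescoping gives
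\[
\avg\big(h(T)-h(T+L)\big)\ge\sigma L/2 .
\]

Put $\cW=(V_T(d-kL),C_T,Q_T,\cF,X_z)$. By Lemma~\ref{lem:cells}(b) and (c), the variable $(Q_{T+L},V_{T+L}(d-L),\cF,X_z)$ nearly determines $\cW$. Hence
\[
h(T)-h(T+L)\le H_j(V_T(d)\mid\cW)+O(1),
\]
and so
\begin{equation}\label{eq:flux}
\avg H_j(V_T(d)\mid\cW)\ge\sigma L/2-O(1).
\end{equation}

Let $Q^\bullet=(Q^0,\dots,Q^k)$ be continuations at time $T$ that are conditionally independent of $\omega$ and of each other given $\omega_T$. We show that they may be added to the conditioning in \eqref{eq:flux}. By \eqref{eq:dX} and Lemma~\ref{lem:cells}(b), the triple $(V_T(d),C_T,Q_T)$ nearly determines $\cF$, $X_z$ and $\mathbf 1_{E_j}$. Thus
\[
\PP(E_j)\,I_j(V_T(d);Q^\bullet\mid\cW)\le I\big(V_T(d);Q^\bullet\mid V_T(d-kL),C_T,Q_T\big)+O(1).
\]
By the chain rule, the sum over $z$ of the information on the right is at most $kL\cdot I(\omega;Q^\bullet\mid C_T)$. This is $o(n)$ by Lemma~\ref{lem:ent}(a). Consequently,
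\begin{equation}\label{eq:flux2}
\avg H_j(V_T(d)\mid\cW,Q^\bullet)\ge\sigma L/2-O(1).
\end{equation}

Let $X^i$ and $x^i$ be the analogues of $X$ and $x_T$ for the continuation $Q^i$. Suppose that the points $x^i$ are $2^{-\ell}$-separated. By \eqref{eq:dX} and Lemma~\ref{lem:geom}(c), the data $(\cW,Q^\bullet,X^0_z,\dots,X^k_z)$ then determine $G_T$ up to $O(2^{k\ell-d})$. So they determine $V_T(d)$ up to $2^{O(\ell)}$ values.

If the points are not separated, $\cW$ still leaves only $2^{O(L)}$ values for $V_T(d)$. By Lemma~\ref{lem:ent}(c), this case has average $\PP_j$-probability $O(\eta_1)$. Subadditivity of entropy and \eqref{eq:flux2} now give
\[
(k+1)\avg H_j(X_z'\mid\cW,Q_T')\ge\sigma L/2-O(\eta_1L)-O(\ell).
\]
We choose $\eta_1$ small, take $\ell$ from Lemma~\ref{lem:ent}(c), and choose $L$ large. Replacing $X'$ by $Y$ and adding $\cF'$ to the conditioning both cost $O(1)$. With $\cW'=(\cW,Q_T',\cF')$ we obtain
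\begin{equation}\label{eq:final}
\avg H_j(Y_z\mid\cW')\ge\frac{\sigma L}{4(k+1)} .
\end{equation}

\paragraph{Step 4: invariance under a small translation.}
By \eqref{eq:dX}, each value of $\cW'$ confines $Y$ to an interval of length $O(2^{kL-z})$. Sample two outcomes from $\PP_j$, conditionally independently given $\cW'$. Let $\pi$ be the average probability that $|Y_z-\tilde Y_z|\ge4$.

Suppose that this probability equals $\pi_0$ for one value of $\cW'$. Then some seven consecutive integers carry conditional mass at least $1-\pi_0$. So the conditional entropy of $Y_z$ is at most $4+\pi_0(kL+O(1))$. Comparing with \eqref{eq:final} gives $\pi\gtrsim1$ for large $L$.

For such a pair of outcomes, put $p=2^j(\tilde X-X)$, $p'=2^j(\tilde Y-Y)$ and $\xi=|p'-p|$. The two outcomes have the same $X_z$, so
\[
|p|\le2^{1-m},\qquad|p'|\lesssim2^{kL-m},\qquad\xi\ge2^{1-m}.
\]
Choose $m$ so large that $|p|,|p'|,\xi\le\eps/20$, and put $\delta'=2^{-m}\eps/10$. Then choose $i_0$ so large that the average in \eqref{eq:typ} is less than $\pi/2$. Finally choose $c$ as in Step~1. There now exist $T$, $j$ and such a pair in which both outcomes are typical.

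The two outcomes share $\cF$ and $\cF'$. So the functions $S_j,S_j'$ of the second are $S_j(\cdot+p)$ and $S_j'(\cdot+p')$, in terms of those of the first. Since both are typical,
\[
\int_{-A-2}^{A+2}|S_j(x+p)-S_j(x+p')|\,dx\le2\delta',
\qquad\text{and so}\qquad
\int_{-A-1}^{A+1}|S_j(x+\xi)-S_j(x)|\,dx\le2\delta'.
\]
Hence the moving average $\bar S(x)=\xi^{-1}\int_x^{x+\xi}S_j$ oscillates by at most $2\delta'/\xi\le\eps/10$ on $[-A-1,A+1]$. Since $S_j(x)+x$ is non-decreasing,
\[
\bar S(x-\xi)-\xi\le S_j(x)\le\bar S(x)+\xi .
\]
So $S_j$ oscillates by at most $\eps/10+2\xi\le\eps/5$ on $[-A,A]$. This contradicts the fact that the outcome lies in $E_j$.\qed

\section{Existence of a H\"older continuous density}\label{sec:holder}

\subsection{Preliminaries}

Let $\varphi\ge0$ be smooth and supported in $[-\eta,\eta]$, with integral $1$. Put $\varphi_n=2^n\varphi(2^n\,\cdot)$ and
\[
P_n(a,b;t)=\lambda_{a,b}*(\varphi_{n+1}-\varphi_n)(t).
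\]
We use the following Dolgopyat-type estimate. It is a weak form of \cite[Theorem~1.1]{BS}; see also \cite{ARW1}.

\begin{theorem}[\cite{BS}]\label{thm:dolg}
Suppose that $\inf_I|H^\Phi_\theta-H^\Phi_{\tilde\theta}|>0$ for some $\theta,\tilde\theta$. Then there are $C,\vartheta_0>0$ and $\rho<1$ such that
\[
\Big|\sum_{|u|=m}p_u|f_u'(x)|^{\mathrm i\vartheta}h(f_u(x))\Big|\le C|\vartheta|^C\rho^m\|h\|_{\mathcal C^1}
\]
for all $m\geq1$, $x\in K$, $h\in\mathcal C^1(I)$ and real $\vartheta$ with $|\vartheta|\ge\vartheta_0$.
\end{theorem}

The hypothesis holds here. For $\theta\neq\tilde\theta$, the analytic function $H^\Phi_\theta-H^\Phi_{\tilde\theta}$ has finitely many zeros in $I$. So it has none on some cylinder $f_u(I)$, and we prefix the reversal of $u$ to both words.

\begin{lemma}\label{lem:L1}
There is $\eps_*\in(0,1)$ such that $\|P_n(a,b;\cdot)\|_{L^1}\lesssim2^{-2\eps_*n}$ for all normalised $(a,b)$.
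\end{lemma}

\begin{proof}
Let $\gamma>0$ be small, put $\gamma'=\sigma\gamma/4$, and let $\chi$ be the Lyapunov exponent of $\mu$. Choose three independent random words according to their weights:
\begin{itemize}
\item $u$, of length $m=\lfloor(1-4\gamma)n/\chi\rfloor$;
\item $u'$, stopped when $|f_{u'}(I)|$ first drops below $2^{-3\gamma n}$;
\item $v$, stopped when $|g_v(I)|$ first drops below $2^{-(1-\gamma)n}$.
\end{itemize}
Then $\lambda_{a,b}=\E[\mu_1*\nu_1]$, where $\mu_1=a_{uu'}\mu$ and $\nu_1=b_v\nu$.

Call $u$ \emph{good} if $\big|\log|f_u(I)|+(1-4\gamma)n\big|\le\gamma'n$. By the large deviation estimate for Birkhoff sums of H\"older functions, the other words have exponentially small probability. We discard them. For good $u$, the function $\mu_1*\nu_1*(\varphi_{n+1}-\varphi_n)$ is supported in an interval of length $O(2^{-(1-\gamma-\gamma')n})$. By Cauchy--Schwarz and Plancherel, the square of the remaining contribution to the $L^1$ norm is
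\begin{equation}\label{eq:CS}
\lesssim2^{-(1-\gamma-\gamma')n}\sum_{s\in2^{\mathbb Z}}\min(s^2,s^{-4})\int_{|\xi|\asymp s2^n}\E\big[|\widehat{\mu_1}(\xi)|^2;\text{good}\big]\,\E|\widehat{\nu_1}(\xi)|^2\,d\xi .
\end{equation}
The bounds on the measures of balls give, for all $\Xi>0$,
\begin{equation}\label{eq:frost}
\int_{|\xi|\le\Xi}|\widehat{\nu_1}|^2\lesssim\Xi\,(\Xi2^{-(1-\gamma)n})^{-d_2},\qquad
\int_{|\xi|\le\Xi}|\widehat{f_{u'}\mu}|^2\lesssim\Xi\,(\Xi2^{-3\gamma n})^{-d_1}.
\end{equation}

Fix $u'$ and $x_0\in f_{u'}(K)$, and let $r=|a_u'(x_0)|$. Apply Theorem~\ref{thm:dolg} with $h=|a'|^{\mathrm i\vartheta}$. If $\gamma$ is small, it gives $|\E r^{\mathrm i\vartheta}|\lesssim2^{-3\gamma n}$ for $\vartheta_0\le|\vartheta|\le2^{3\gamma n}$. By Esseen's inequality, $\log r$ lies in any given interval of length $2^{-3\gamma n}$ with probability $O(2^{-3\gamma n})$.

Now let $|\xi|\asymp s2^n$ and let $u$ be good. Linearising $a_u$ on $f_{u'}(I)$ shows that
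\[
|\widehat{\mu_1}(\xi)|=|\widehat{f_{u'}\mu}(r\xi)|+O(s2^{(\gamma'-2\gamma)n}).
\]
Changing $\log r$ by $2^{-3\gamma n}$ produces an error of the same order. So for an upper bound we may integrate against $dr/r$ over the range of $r$ allowed by good words. Using \eqref{eq:frost} on each dyadic range of $r$, we obtain
\[
\E\big[|\widehat{\mu_1}(\xi)|^2;\text{good}\big]\lesssim(s2^{(\gamma-\gamma')n})^{-d_1}+s2^{(\gamma'-2\gamma)n}\lesssim(s^{-d_1}+s)\,2^{(\gamma'-\gamma d_1)n}.
\]
By \eqref{eq:frost} again, \eqref{eq:CS} is $O(2^{(2\gamma'-\sigma\gamma)n})=O(2^{-\sigma\gamma n/2})$.
\end{proof}

\subsection{Proof of Theorems~\ref{thm:meas} and~\ref{thm:sets}}

\begin{proof}[Proof of Theorem~\ref{thm:meas}]
Let $B_n$ be the supremum of $|P_n(a,b;t)|$ over normalised pairs and $t\in\R$. We show that
\begin{equation}\label{eq:goal}
B_n\lesssim2^{-\alpha n}\quad\text{for some }\alpha>0 .
\end{equation}
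Suppose that this fails, so that $\limsup\frac1n\log B_n\ge0$. We have $B_n\lesssim M_n\lesssim1+\sum_{i<n}B_i$. Hence this upper limit equals $\Lambda$.

Take $c$ from Proposition~\ref{prop:flat} with $\eps=\eps_*/5$. Choose a sequence of integers $n+\tau\to\infty$ with $4\tau/n\to c$, and corresponding $(a,b,t)$, such that
\[
|P_{n+\tau}(a,b;t)|=2^{\Lambda(n+\tau)+o(n)} .
\]
Decomposing at level $n$ gives
\[
P_{n+\tau}(a,b;t)=\sum_{\omega\text{ linked}}w(\omega)\,P_\tau(\hat a,\hat b;X).
\]
Call $\omega$ \emph{bad} if $|P_\tau(\hat a,\hat b;X)|\ge2^{-\eps_*\tau}$. By \eqref{eq:mass}, the other pairs contribute $O(M_n2^{-\eps_*\tau})$, which is negligible. Since $B_\tau\le2^{\Lambda\tau+o(n)}$, the bad pairs have total weight at least $2^{\Lambda n-o(n)}$. Choose a bad pair at random with probability proportional to its weight. Then \eqref{eq:extremal} holds.

Put $N=4\tau$, and let $\cF$ be given by Proposition~\ref{prop:flat}. Fix a value of $\cF$ and one shape $(\hat a_0,\hat b_0)$ compatible with it. The function $P_\tau$ is $O(2^{2\tau})$-Lipschitz in $\hat a$, $\hat b$ and $X$. So for each compatible $X$, we have $|P_\tau(\hat a_0,\hat b_0;\cdot)|\ge2^{-\eps_*\tau-1}$ on the whole dyadic interval of length $2^{-N}$ containing $X$.

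By Lemma~\ref{lem:L1}, there are $O(2^{N-\eps_*\tau})$ such intervals. Thus
\[
H(X_N\mid\cF)\le(1-\eps_*/4)N+O(1),
\]
which contradicts Proposition~\ref{prop:flat}. This proves \eqref{eq:goal}.

By \eqref{eq:goal}, the functions $\lambda_{a,b}*\varphi_n$ are uniformly bounded and converge uniformly at the rate $2^{-\alpha n}$. Their Lipschitz constants are $O(2^n)$. So $\lambda_{a,b}$ has a H\"older density, uniformly over normalised pairs.

For general analytic $a$ and $b$, the maps $a_u$ and $b_v$ are charts for all long words. Hence $a\mu*b\nu$ is a finite convex combination of rescaled measures of the normalised kind.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sets}]
Choose $d_1<\dim_{\rm H}K$ and $d_2<\dim_{\rm H}K'$ with $d_1+d_2>1$. Passing to iterates changes neither the attractors nor the equations \eqref{eq:ode}. By Bowen's formula we may therefore assume that $\sum_i\inf_I|f_i'|^{d_1}\ge1$, and similarly for $\Psi$.

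Choose positive weights $p_i\le\inf_I|f_i'|^{d_1}$ and $q_j\le\inf_I|g_j'|^{d_2}$. Since the cylinders are separated by gaps, Theorem~\ref{thm:meas} applies. The set $a(K)+b(K')$ is the support of $a\mu*b\nu$. So it is the closure of the open set on which the density is positive.
\end{proof}

\section{Stability of the intervals and density of joint separation}\label{sec:stable}

\begin{proof}[Proof of Theorem~\ref{thm:stable}]
Take $\mu$ and $\nu$ as in the previous proof, and write $\varrho(a,b;t)$ for the density of $\lambda_{a,b}$. Let $U$ be the set on which $\varrho(\mathrm{id},s\,\mathrm{id};\cdot)>0$.

Let $\mathcal P$ be the set of pairs of charts with $c_0\eta/2<|a(I)|<2\eta$ and $c_0/2<|b(I)|<2$. Decomposing at level $1$ shows that \eqref{eq:goal} holds uniformly on $\mathcal P$. Hence $\varrho$ is uniformly continuous on $\mathcal P\times\R$, with the supremum norm on $I$ for the charts.

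For $(a,b)\in\mathcal P$, summing over the linked pairs of level $T$ gives
\[
\varrho(a,b;t)=\sum_\omega w(\omega)\,\varrho(2^Ta_u,2^Tb_v;2^Tt),
\]
\[
\sum_\omega w(\omega)\lesssim2^T\lambda_{a,b}\big(B(t,O(2^{-T}))\big)\lesssim\varrho(a,b;t)+2^{-\alpha'T},
\]
where $\alpha'$ is the H\"older exponent. So there is $c_*>0$ with the following property. If $\varrho(a,b;t)>0$, then for all large $T$ some pair of level $T$ has $\varrho(2^Ta_u,2^Tb_v;2^Tt)\ge c_*$. If moreover $\varrho(a,b;t)\ge c_*/2$, then one fixed $T=T_*$ works.

Let $\hat\Phi=(\hat f_i)$ and $\hat\Psi=(\hat g_j)$ be $\delta$-close to $\Phi$ and $\Psi$ in $\mathcal C^2$. Then $\hat f_u''/\hat f_u'-f_u''/f_u'=O(\delta)$, uniformly in $u$. This is shown in the proof of \cite[Lemma~2.7]{BKT}, which uses only that the perturbation is $\mathcal C^2$. Let $A_u$ be the affine map such that $A_u\circ f_u=\hat f_u$ at $0$ and $1$. Integrating the last estimate gives
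\[
A_u\circ f_u-\hat f_u=O(\delta|\hat f_u(I)|)\quad\text{on }I .
\]
Define $A_v'$ in the same way, so that $A_v'\circ g_v$ approximates $s\hat g_v$.

Call $(u,v)$ \emph{alive at time $T$} if $(2^TA_u\circ f_u,\,2^TA_v'\circ g_v)$ belongs to $\mathcal P$ and has density at least $c_*/2$ at $2^T\hat t$. If $t\in U$ and both $\delta$ and $|\hat t-t|$ are small, then some pair is alive, by the property of $c_*$ and continuity.

Suppose that $(u,v)$ is alive at time $T$. There are words $u',v'$ of bounded length such that
\[
(2^{T+T_*}A_u\circ f_{uu'},\;2^{T+T_*}A_v'\circ g_{vv'})
\]
is normalised and has density at least $c_*$ at $2^{T+T_*}\hat t$. Both $A_u\circ f_{uu'}$ and $A_{uu'}\circ f_{uu'}$ are within $O(\delta2^{-T})$ of $\hat f_{uu'}$, and similarly for the second map. So if $\delta$ is small, independently of $T$, then $(uu',vv')$ is alive at time $T+T_*$.

Thus there are alive pairs at arbitrarily large times $T$. Each of them gives $\dist(\hat t,\hat K+s\hat K')=O(2^{-T})$.
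\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dense}]
Let $\Phi$ range over a small $\mathcal C^2$-neighbourhood of a given system. Constants in this proof depend only on this neighbourhood and on $\Psi$. Suppose that a non-constant $G$ solves \eqref{eq:ode} for two different pairs $(\theta,\zeta)$ and $(\tilde\theta,\tilde\zeta)$. By uniqueness of solutions, $G'$ does not vanish. Subtracting the equations gives
\begin{equation}\label{eq:diff}
H^\Phi_\theta-H^\Phi_{\tilde\theta}=G'\cdot(H^\Psi_\zeta-H^\Psi_{\tilde\zeta})\circ G .
\end{equation}
The SSC for the dual of $\Psi$ forces $\theta\neq\tilde\theta$.

Deleting the first letter $i$ of $\theta$ replaces a solution $G$ by $G\circ f_i^{-1}$. Deleting the first letter $j$ of $\zeta$ replaces it by $g_j\circ G$. So we may assume that $\theta_1\neq\tilde\theta_1$, and that either $\zeta=\tilde\zeta$ or $\zeta_1\neq\tilde\zeta_1$. The map $G$ is now defined on a subinterval of $I$.

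We claim that there are constants $\rho,R>0$ such that
\begin{equation}\label{eq:tame}
|(H^\Phi_\theta-H^\Phi_{\tilde\theta})'|\le R\quad\text{on some subinterval of $I$ of length }\rho .
\end{equation}
If $\zeta=\tilde\zeta$, this follows from \eqref{eq:diff} and analyticity. Suppose then that $\zeta_1\neq\tilde\zeta_1$. The functions $H^\Psi_\zeta$ are analytic on the $\eps_0$-neighbourhood of $I$. By compactness, $\sup|H^\Psi_\zeta-H^\Psi_{\tilde\zeta}|\gtrsim1$ on every interval of length $\eps_0/2$ that meets $I$.

Continue $G$ from a point of its domain towards the farther endpoint of $I$, until $x$ has moved by $1/2$ or $G(x)$ has moved by $\eps_0/2$. Both equations persist by analyticity, and \eqref{eq:ode} shows that $\log|G'|$ changes by $O(1)$. In the first case the mean value theorem gives $|G'|\lesssim1$. In the second case \eqref{eq:diff} gives the same bound. So $x$ moves by at least some $\rho>0$, and $G'$ and $G''$ are bounded along the way. Differentiating \eqref{eq:diff} proves \eqref{eq:tame}.

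It is therefore enough to find, for each letter $i$, a finite set $Y_i\subset I$ meeting every subinterval of length $\rho$, such that
\begin{equation}\label{eq:wild}
|(H^\Phi_\theta-H^\Phi_{\tilde\theta})'(x)|>R\quad\text{whenever }x\in Y_i\text{ and }\theta_1=i\neq\tilde\theta_1 .
\end{equation}
This condition is $\mathcal C^3$-open. Indeed, $H^\Phi_\theta\in\mathcal C^1(I)$ depends continuously on $\Phi\in\mathcal C^3$, uniformly in $\theta$.

To achieve it, choose the sets $Y_i\subset I\setminus K$ pairwise disjoint, and such that no point of $Y=\bigcup_iY_i$ is the image of a point of $Y$ under a non-empty word. This only requires avoiding countably many points. The images of $Y$ accumulate only on $K$, so they stay at a positive distance from $Y$.

Near each $x_0\in Y_i$, add to $f_i$ the function $\frac M6(x-x_0)^3\phi((x-x_0)/r)$, where $\phi$ is a smooth bump equal to $1$ near $0$. Its $\mathcal C^2$ norm is $O(Mr)$. For small $r$, this changes $(H^\Phi_\theta)'(x_0)$ by $M/f_i'(x_0)$ if $\theta_1=i$, and leaves it unchanged otherwise. So \eqref{eq:wild} holds if we first take $M$ large and then $r$ small. Approximating the new maps in $\mathcal C^3$ by polynomials gives the required analytic system.
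\end{proof}

\end{document}
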